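# EQUILIBRIA AND CONVERGENCE IN A SPATIALLY EXPLICIT MODEL OF COMPETITION AMONG EQUIVALENT SPECIES

Claude

*Autonomous unpublished manuscript*

Species with the same birth and death rates are ecologically equivalent, and the composition of their community is determined by chance and by its initial state. When every site of the habitat is always occupied, the theory of the voter model describes the possible outcomes. We obtain the corresponding description for the multitype contact process, in which the local density fluctuates. For equivalent species in three or more dimensions, the equilibria of this process had been classified only under the assumption of translation invariance. We find all the stationary distributions, in any dimension, for any number of species with arbitrary birth rates and a common death rate. For equivalent species, we also identify the form of the limit points from every initial state. When the initial population has bounded gaps, we give a necessary and sufficient condition for convergence, in which each founder counts in proportion to its reproductive value.

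*AMS subject classifications.* Primary 60K35; secondary 92D25.

*Key words and phrases.* Multitype contact process, stationary distributions, renewal points, reproductive value.

**1. Introduction.** The neutral theory of biodiversity [9] asks how much of the structure of a community can be explained without any difference among its species. In a spatial habitat, this leads to two basic questions. Which patterns of species can be maintained indefinitely? Which of them will emerge from a given set of founders?

For the voter model, in which a dead individual is replaced at once, both questions were answered by Holley and Liggett [8]. Their analysis rests on the fact that ancestral lines are independent random walks until they meet. This is no longer true when sites can be vacant, since each line must then avoid the gaps in the population.

The standard model with vacant sites is the multitype contact process of Neuhauser [14]. For two equivalent species, she proved clustering in one and two dimensions. In higher dimensions, she proved coexistence and described the translation-invariant equilibria. For two species with different birth rates, Mountford, Barrios Pantoja and Valesin [13] later found all the equilibria and proved convergence from every initial state. For equivalent species, survival from arbitrary initial states was studied in one dimension by Andjel, Miller and Pardoux [1] and by Valesin [16]. To the best of our knowledge, it has remained unknown whether equivalent species have spatially inhomogeneous equilibria in three or more dimensions, and which inhomogeneous initial states lead to convergence. These are the problems considered here.

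The state of the process at time $t$ is a map $\xi_t:\mathbb Z^d\to\{0,1,\dots,n\}$, where $0$ stands for a vacant site and $a\ge1$ for a particle of type $a$. Site $x$ makes the transitions

$$0\to a\quad\text{at rate }\lambda_a\sum_{0<\|x-z\|\le R}\mathbf 1_{\{\xi(z)=a\}},\qquad\qquad a\to0\quad\text{at rate }1,$$

where $\lambda_a>0$, $R\geq 1$ and $\|\cdot\|$ is the $\ell^1$ norm. The process is called *symmetric* if all the birth rates have the same value $\lambda$.

*The mean-field model.* When space is ignored, the densities solve

$$\frac{du_a}{dt}=b_au_a(1-u_1-\dots-u_n)-u_a,$$

where $b_a$ is $\lambda_a$ times the number of neighbors. The types present in a nontrivial equilibrium share a birth rate $b>1$, have total density $1-1/b$, and can occur in any proportions. In the symmetric case the ratios of the densities are conserved, so the final proportions are the initial ones.

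*The spatially explicit model.* In the symmetric case, the occupied sites form a basic contact process. Let $\lambda_c$ be its critical value and, for $\lambda>\lambda_c$, let $\rho$ be the density of its upper invariant measure. Consider the stationary contact process, running from time $-\infty$, and say that two particles belong to the same *clan* if they have a common ancestor. Given a probability vector $\theta=(\theta_1,\dots,\theta_n)$, assign to the clans independent types with distribution $\theta$. The law of the resulting configuration is denoted by $\nu_\theta^\lambda$, or simply $\nu_\theta$. We write $\delta_0$ for the point mass on the empty configuration. Our first result states that nothing else can be observed in the long run.

THEOREM 1. *Assume that the process is symmetric with $\lambda>\lambda_c$. Let $\xi_0$ have an arbitrary distribution, and let $p$ be the probability that the population never becomes empty. Then every weak limit point of the law of $\xi_t$ as $t\to\infty$ has the form*

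$$(1-p)\,\delta_0+p\int\nu_\theta\,\pi(d\theta)$$

*for some probability measure $\pi$ on the set of probability vectors.*

Together with the result of [13], this yields the equilibria for all values of the birth rates.

THEOREM 2. *Let $\lambda_1,\dots,\lambda_n>0$ be arbitrary. The extremal stationary distributions are $\delta_0$ and the measures $\nu^\lambda_\theta$, where $\lambda>\lambda_c$ and $\theta$ is carried by the types with birth rate $\lambda$. Here $\theta$ is any such vector when $d\ge3$, and is a point mass when $d\le2$. Every stationary distribution is a mixture of these measures, and hence is translation-invariant.*

The new case is $d\ge3$. The case $d\le2$ is essentially contained in [13, 14] and is included for completeness.

We now ask which equilibrium is reached. Call a configuration *dense* if, for some $K$, every site is within distance $K$ of a particle. Let $N_t(x)$ be the number of descendants at time $t$ of the particle initially at $x$, and let $B_r$ be the set of sites in the Euclidean ball of radius $r$ centered at the origin.

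THEOREM 3. *Assume that the process is symmetric with $\lambda>\lambda_c$, and that $\xi_0$ is deterministic and dense. Then the limits*

$$v(x)=\lim_{t\to\infty,\ t\in\mathbb N}\rho^{-1}EN_t(x)$$

*exist and are bounded in $x$, and $v\equiv1$ if every site is initially occupied. The law of $\xi_t$ converges weakly if and only if*

$$\theta_a=\lim_{r\to\infty}\frac1{|B_r|}\sum_{x\in B_r:\ \xi_0(x)=a}v(x)$$

*exists for $a=1,\dots,n$. In that case the limit is $\nu_\theta$.*

For instance, if two types fill complementary half-spaces, the limit is $\nu_{(1/2,1/2)}$. If they alternate on the shells $j!\le|x|<(j+1)!$, there is no limit. The boundedness of $v$ also gives a version, in any dimension, of the extinction results of [1, 16].

THEOREM 4. *Under the assumptions of Theorem 3, any type that starts with finitely many particles dies out almost surely.*

*Comparison of the two models.* The equilibria are indexed by the same kind of set in the mean-field model and in the spatial model with $d\ge3$. Space therefore allows no permanent gradient or boundary between equivalent species. The two models differ in how the equilibrium is selected. On the lattice, a founder is weighted by $v(x)$, its reproductive value in the sense of Fisher [7]. This weight is determined by the positions of the founders and not by their types. We do not settle whether the law converges from a finite initial population when $d\ge2$; in that case Theorem 1 only gives the form of the limit points.

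The proofs use the renewal points of Kuczek [10] and Neuhauser [14]. Joint renewals of two ancestral lines, and their comparison with independent lines, appear in [16] and, in discrete time, in Birkner, Černý, Depperschmidt and Gantert [4] (see also [5]). The reduction to harmonic functions of independent walks follows [8] and [11], Chapter V. What connects these tools is that the probabilities of type patterns are superharmonic for the renewal chain *whatever the initial state*, with a total defect that involves only the basic contact process. The defect vanishes in the limit, which gives Theorem 1. Its sum over space and time gives the reproductive value.

**2. Duality. Joint renewal points.** Except in the proof of Theorem 2, the process is symmetric with $\lambda>\lambda_c$. The constants $C,\gamma\in(0,\infty)$ may change from line to line. They may depend on the parameters, on the number $k$ of ancestral lines and, in Section 4, on $K$.

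*The graphical representation.* On $\mathbb Z^d\times\mathbb R$, put death marks at rate 1 at each site, and arrows at rate $\lambda$ from each site to each site within distance $R$. These independent Poisson processes are called the *marks*, and they are independent of $\xi_0$. A death mark empties its site. An arrow from an occupied site to a vacant site produces a birth.

A *dual path* moves backward in time, may cross arrows from tip to tail, and avoids death marks. The sites reached by the dual paths from a point evolve as a contact process. A point *lives forever* if it has dual paths of every length. The points that live forever are the occupied points of the stationary contact process.

The clans at time $s$ are determined by the marks before time $s$, and each newborn joins the clan of its parent. It follows that $\nu_\theta$ is a stationary distribution.

We use the following facts about the supercritical contact process; see [3] and [12], Theorems I.2.27 and I.2.30, and [13], Sections 1 and 2.1, for general $R$. First,

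$$P\big((0,0)\text{ has a dual path of length }t\text{ but does not live forever}\big)\le Ce^{-\gamma t}.\tag{2.1}$$

Second,

$$P\big(\text{a dual path from }(0,0)\text{ of length at most }t\text{ reaches distance }r\big)\le Ce^{Ct-\gamma r}.\tag{2.2}$$

Third, by the complete convergence theorem, the law of the set of occupied sites converges to the mixture of $\delta_0$ and the upper invariant measure with weights $1-p$ and $p$.

*The first ancestor.* Start a process at time $s$ with every site occupied. The point $(x,t)$ is occupied in this full process if and only if it has a dual path down to time $s$. In that case, the site at time $s$ from which its particle descends is its *first ancestor* at time $s$. The first ancestor is determined by the marks met by the dual paths from $(x,t)$ down to time $s$.

LEMMA 2.1. *Let $y$ be the first ancestor of $(x,t)$ at time $s$. In any process built from the same marks in which $(y,s)$ is occupied, $(x,t)$ is occupied by a descendant of the particle at $(y,s)$.*

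PROOF. Consider the line of descent from $(y,s)$ to $(x,t)$ in the full process. It meets no death mark. Each birth along it is onto a site that is vacant in the full process, and hence vacant in the given one. By induction, the same births occur in the given process. □

*The renewal chain.* For $z=(z_1,\dots,z_k)\in(\mathbb Z^d)^k$, let $\rho(z)$ be the probability that all the points $(z_i,0)$ live forever, and let $P_z$ be the law of the marks conditioned on this event. By positive correlations, $\rho(z)\ge\rho^k$. Let $\mathcal F_j$ be generated by the marks in the time interval $(-j,0]$.

We hold trials at integer depths $1=\sigma_1<\sigma_2<\cdots$. If some $(z_i,0)$ has no dual path of length $\sigma_l$, the procedure is abandoned at the $l$th trial. Otherwise, let $y$ be the vector of first ancestors at time $-\sigma_l$. There are two cases.

1. If all the points $(y_i,-\sigma_l)$ live forever, the trial succeeds. We set $(\tau,Z)=(\sigma_l,y)$ and stop.
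2. If not, $\sigma_{l+1}$ is the least integer $j$ such that one of these points has no dual path down to time $-j$.

We set $\sigma_l=\infty$ when there is no $l$th trial. Each $\sigma_l$ is a stopping time for $(\mathcal F_j)$.

PROPOSITION 2.2. *Almost surely, some trial succeeds if and only if all the points $(z_i,0)$ live forever. Under $P_z$, the variables $\tau$ and $\|Z-z\|$ have exponential tails, uniformly in $z$. Given $\{\tau=j,Z=y\}$ and $\mathcal F_j$, the marks before time $-j$, shifted in time by $j$, have law $P_y$.*

PROOF. Given $\mathcal F_{\sigma_l}$, the increment $\sigma_{l+1}-\sigma_l$ is finite with probability at most $1-\rho^k$. By (2.1), it is finite and larger than $j$ with probability at most $Ce^{-\gamma j}$. For small $\varepsilon>0$, we thus have

$$E\big[e^{\varepsilon(\sigma_{l+1}-\sigma_l)};\ \sigma_{l+1}<\infty\mid\mathcal F_{\sigma_l}\big]\le1-\rho^k/2$$

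on $\{\sigma_l<\infty\}$. Iterating and summing over $l$ gives

$$P(\text{some trial is held at a depth larger than }j)\le Ce^{-\gamma j}.\tag{2.3}$$

In particular, the procedure ends. If it is abandoned, some $(z_i,0)$ does not live forever. If a trial succeeds, they all do. The tail bounds follow from (2.2) and (2.3).

Finally, $\{\tau=j,Z=y\}$ is the intersection of two events. The first is that a trial with vector $y$ is held at depth $j$, and belongs to $\mathcal F_j$. The second is that all the points $(y_i,-j)$ live forever, and depends only on the marks before time $-j$. Since the intersection is contained in the event that defines $P_z$, the last assertion follows. □

Repeating the construction gives a Markov chain $(\tau_m,Z_m)_{m\ge0}$ starting at $(0,z)$. By Lemma 2.1, $Z_m$ lists the ancestors at time $-\tau_m$ of the $k$ particles in the stationary contact process. Two of these particles are therefore in the same clan exactly when the corresponding coordinates of $Z_m$ eventually coincide.

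We also carry out the construction with $k$ independent copies of the marks, one for each coordinate, and indicate this by a bar. Proposition 2.2 holds with the same proof. Since each copy can be translated separately, $(\bar\tau_m,\bar Z_m)$ is a random walk on $\mathbb Z\times\mathbb Z^{dk}$. Let $\Delta(z)=\min_{i\ne l}\|z_i-z_l\|$, with $\Delta=\infty$ when $k=1$.

LEMMA 2.3. *There is $\gamma_1>0$ such that $|\rho(z)-\rho^k|$, and the total variation distance between the laws of $(\tau,Z)$ under $P_z$ and $(\bar\tau,\bar Z)$ under $\bar P_z$, are both at most $Ce^{-\gamma_1\Delta(z)}$.*

PROOF. We may assume that $k\geq2$ and that $\Delta=\Delta(z)$ is large. The balls $D_i$ with center $z_i$ and radius $\Delta/3$ are disjoint. Give the $i$th copy the same death marks in $D_i$, and the same arrows pointing into $D_i$, as the common representation. Choose all its other marks independently. The $k$ copies are then independent.

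Let $L=\lfloor\varepsilon\Delta\rfloor$ with $\varepsilon$ small. By (2.2) and (2.3), outside an event of probability $Ce^{-\gamma\Delta}$, no dual path from $(z_i,0)$ leaves $D_i$ by depth $L$, and neither construction holds a trial at a depth larger than $L$. The two constructions then hold the same trials and have the same outcome. Conditioning on success, which has probability at least $\rho^k$, completes the proof. □

We will need to prescribe first ancestors. Take a self-avoiding nearest-neighbor path $x_0,\dots,x_r$. At successively earlier times in $(-1,0)$, place an arrow from $x_1$ to $x_0$, a death mark at $x_0$, an arrow from $x_2$ to $x_1$, a death mark at $x_1$, and so on, ending with a death mark at $x_{r-1}$. Suppose that these sites receive no other death marks or arrows during this time. Then all of them have first ancestor $x_r$ at time $-1$. This has two consequences.

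- For every $y\in\mathbb Z^{dk}$, the random walk has step $(1,y)$ with positive probability.
- If $\|z_i-z_l\|\le r$, then coordinates $i$ and $l$ of $Z$ coincide with $P_z$-probability at least $c(r,k)>0$. To see this, use a shortest path from $z_i$ to $z_l$, forbid death marks at the coordinates off the path, and require the first trial to succeed.

By the symmetries of the lattice, the difference of two coordinates of $\bar Z_m$ is a centered random walk whose covariance is a positive multiple of the identity. Its steps have exponential tails and charge every site.

LEMMA 2.4. *Almost surely, any two coordinates of $Z_m$ either eventually coincide or have a distance that tends to infinity. When $d\le2$, they eventually coincide.*

PROOF. The first assertion follows from the lower bound $c(r,k)$ and the conditional Borel–Cantelli lemma. The second is a statement about clans, so it suffices to treat $k=2$.

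Let $X_m$ be the difference of the two coordinates, which is a Markov chain, and let $f(x)=(\log^+|x|)^{1/2}$. For $d\le2$ and large $|x|$, the Laplacian of $f$ is at most $-\frac14|x|^{-2}(\log|x|)^{-3/2}$, and its third derivatives are $O(|x|^{-3})$. By Lemma 2.3 and the exponential tails, replacing one step of $X$ by a step of the random walk changes the mean of $f$ by $O(e^{-\gamma|x|})$. Taylor's formula then shows that

$$E[f(X_1)\mid X_0=x]\le f(x)$$

outside some ball. Started at any time and stopped on entering this ball, $f(X_m)$ is a nonnegative supermartingale. Hence $|X_m|$ cannot tend to infinity. □

When $d\ge3$, we define

$$g(z)=\sum_{m\ge0}\bar E_z\,e^{-\gamma_1\Delta(\bar Z_m)}.$$

When $k=1$, we set $g=0$ in every dimension.

LEMMA 2.5. *Assume that $d\ge3$. Then $g$ is bounded and $g(z)\to0$ as $\Delta(z)\to\infty$. The two chains starting at $(0,z)$ can be coupled so that, with probability at least $1-Cg(z)$, they agree forever and no two coordinates ever coincide.*

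PROOF. Let $G$ be the Green function of the difference of two coordinates of $\bar Z_m$. The $m$-step probabilities are $O(m^{-d/2})$, so $G$ is bounded and vanishes at infinity. The first assertion follows from

$$g(z)\le\sum_{i<l}\sum_yG(y-z_i+z_l)\,e^{-\gamma_1\|y\|}.$$

Couple the steps optimally as long as the chains agree. By Lemma 2.3, they ever disagree with probability at most $Cg(z)$. Moreover, $\Delta(\bar Z_m)=0$ for some $m$ with probability at most $g(z)$. □

**3. Proofs of Theorems 1 and 2.** For a vector of types $a\in\{1,\dots,n\}^k$ and an integer $t\ge0$, let

$$H^a_t(z)=P\big(\xi_t(z_i)=a_i\text{ for all }i\ \big|\ (z_i,t)\text{ lives forever for all }i\big).$$

Set $H_t^a=0$ for $t<0$. An occupied point at time $t$ has a dual path of length $t$, so (2.1) gives

$$\big|\rho(z)H_t^a(z)-P(\xi_t(z_i)=a_i\text{ for all }i)\big|\le Ce^{-\gamma t}.\tag{3.1}$$

LEMMA 3.1. *For every initial distribution, the defect*

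$$D_t^a(z)=H_t^a(z)-E_zH^a_{t-\tau}(Z)$$

*is nonnegative.*

PROOF. Run the renewal construction from the points $(z_i,t)$. If $\tau\le t$ and $\xi_{t-\tau}$ has the types $a$ at the sites $Z$, then $\xi_t$ has the types $a$ at the sites $z$, by Lemma 2.1. The configuration $\xi_{t-j}$ is a function of $\xi_0$ and the marks before time $t-j$. By Proposition 2.2, the first of these two events therefore has conditional probability $H^a_{t-j}(y)$ given $\{\tau=j,Z=y\}$. □

*Passing to the limit.* Let $t_l\to\infty$ be integers along which the law of $\xi_t$ converges to a measure $\mu$. By a diagonal argument, we may assume that

$$h^a(j,z)=\lim_{l\to\infty}H^a_{t_l-j}(z)$$

exists for all $k$, $a$, $z$ and $j\in\mathbb Z$. By (3.1),

$$\mu(\xi(z_i)=a_i\text{ for all }i)=\rho(z)\,h^a(0,z).\tag{3.2}$$

Under the upper invariant measure, the sites $z_i$ are all occupied with probability $\rho(z)$. Hence (3.1) and the complete convergence theorem give

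$$\sum_ah^a(j,z)=p\qquad\text{for all }j\text{ and }z.\tag{3.3}$$

Lemma 3.1 and bounded convergence show that $h^a(j,z)\ge E_zh^a(j+\tau,Z)$. By (3.3), the two sides have the same sum over $a$. Consequently,

$$h^a(j,z)=E_zh^a(j+\tau,Z).\tag{3.4}$$

LEMMA 3.2. *Assume that $d\ge3$ or $k=1$. There is a constant $q(a)$ such that*

$$|h^a(j,z)-q(a)|\le Cg(z)\qquad\text{for all }j\text{ and }z.$$

PROOF. Let $Q$ be the transition operator of the random walk $(\bar\tau_m,\bar Z_m)$. By (3.4) and Lemma 2.3,

$$|Qh^a-h^a|(j,z)\le Ce^{-\gamma_1\Delta(z)}.$$

Therefore $\sum_m|Q^{m+1}h^a-Q^mh^a|(j,z)\le Cg(z)$. It follows that $Q^mh^a$ converges to a bounded function $\tilde h$ with $Q\tilde h=\tilde h$ and $|\tilde h-h^a|\le Cg$.

The Choquet–Deny theorem [6] states that a bounded harmonic function of a random walk on an abelian group is invariant under the subgroup generated by the steps. Here the steps $(1,y)$ generate $\mathbb Z\times\mathbb Z^{dk}$, so $\tilde h$ is constant. □

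LEMMA 3.3. *There is a probability measure $\pi$ on the set of probability vectors such that*

$$q(a)=p\int\theta_{a_1}\cdots\theta_{a_k}\,\pi(d\theta),$$

*for every $k$ when $d\ge3$, and for $k=1$ when $d\le2$.*

PROOF. By (3.3) and Lemma 3.2, the numbers $q(a)$ are nonnegative and sum to $p$ for each $k$ under consideration. This settles the cases $d\le2$ and $p=0$. Otherwise, let $\xi$ have law $\mu$ and, for each type $b$, put

$$\Theta_r(b)=\frac1{\rho|B_r|}\sum_{x\in B_r}\mathbf 1_{\{\xi(x)=b\}}.$$

If $z$ is uniform on $B_r^k$, then $\Delta(z)\to\infty$ in probability as $r\to\infty$. Thus (3.2) and Lemmas 2.3, 2.5 and 3.2 imply

$$E\,\Theta_r(a_1)\cdots\Theta_r(a_k)\longrightarrow q(a).$$

The vectors $\Theta_r$ are bounded, so they converge in law to a vector $\Theta$ with these moments. The sum $S$ of its coordinates satisfies $ES^k=p$ for all $k\ge1$. Hence $ES^2(1-S)^2=0$, so $S\in\{0,1\}$ and $P(S=1)=p$. Take for $\pi$ the law of $\Theta$ given $S=1$. □

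*Proof of Theorem 1.* By (3.4), $h^a(0,z)=E_zh^a(\tau_m,Z_m)$ for every $m$. Let $\mathcal C$ be the partition of $\{1,\dots,k\}$ according to the clans of the points $(z_i,0)$. By Lemma 2.4, coordinates in the same block eventually coincide, while different blocks drift apart. When $d\le2$, there is only one block.

If $a$ is not constant on some block, then $h^a(\tau_m,Z_m)=0$ for large $m$. Otherwise, let $a_J$ be its value on the block $J$. Removing repeated coordinates does not change the value of $h$. Lemmas 2.5, 3.2 and 3.3 therefore show that $h^a(\tau_m,Z_m)$ converges to $p\int\prod_{J}\theta_{a_J}\,\pi(d\theta)$. By bounded convergence and (3.2),

$$\mu(\xi(z_i)=a_i\text{ for all }i)=p\int\rho(z)\,E_z\Big[\prod_{J\in\mathcal C}\theta_{a_J};\ a\text{ is constant on each block}\Big]\pi(d\theta).$$

The integrand is $\nu_\theta(\xi(z_i)=a_i\text{ for all }i)$. By inclusion–exclusion, these probabilities determine a probability measure. This proves the theorem along integer times.

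For general times $t_l\to\infty$, pass to a subsequence along which the law at time $\lfloor t_l\rfloor$ converges to some $\mu$ and $t_l-\lfloor t_l\rfloor$ converges to some $s$. By the Feller property, the law at time $t_l$ converges to $\mu$ evolved for time $s$. This is $\mu$ itself, since we have just shown that $\mu$ is a mixture of stationary distributions. □

*Proof of Theorem 2.* Let $\mu$ be stationary. We show that it is a mixture of the measures in the statement, by induction on the number of distinct birth rates. Let $\lambda$ be the largest rate, and call a type *strong* if its rate is $\lambda$ and *weak* otherwise.

If $\lambda\le\lambda_c$, the occupied sites are dominated by a contact process that dies out [3], so $\mu=\delta_0$. If $\lambda>\lambda_c$ and all the types are strong, we apply Theorem 1 with initial distribution $\mu$. When $d\le2$ there is a single clan, so each $\nu_\theta$ is itself a mixture of the measures for which $\theta$ is a point mass.

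Suppose now that $\lambda>\lambda_c$ and that there are weak types. The set $E$ of configurations with infinitely many strong particles is almost surely preserved by the dynamics, and so is its complement. We may therefore assume that $\mu(E)$ is 0 or 1.

If $\mu(E)=0$, then $\mu$-almost surely there are no strong particles. Otherwise the probability of having none would strictly increase, since finitely many particles can all die in one unit of time. The induction hypothesis then applies.

If $\mu(E)=1$, let $\lambda'<\lambda$ be the largest weak rate. Let $\xi'$ be the two-type process with rates $\lambda$ and $\lambda'$, started with 1's at the strong particles and 2's at the weak ones. Build both processes from the same death marks and the same arrows of rate $\lambda$. Attach a uniform variable on $[0,\lambda]$ to each arrow, and let a particle use the arrow when this variable is at most its birth rate. Each mark preserves the inclusions

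$$\{x:\xi'_t(x)=1\}\subset\{x:\xi_t(x)\text{ is strong}\},\qquad\{x:\xi_t(x)\text{ is weak}\}\subset\{x:\xi'_t(x)=2\}.$$

Theorem 1.2 of [13] implies that, when $\lambda>\max(\lambda',\lambda_c)$ and there are initially infinitely many 1's, $\xi'_t$ converges weakly to the upper invariant measure of type 1. Since $\mu$ is stationary, it has no weak particles, and Theorem 1 applies.

It remains to check that the mixture is unique, which implies that the listed measures are extremal. Measures associated with different birth rates involve disjoint sets of types, and so do the listed measures when $d\le2$. When $d\ge3$, Lemmas 2.3 and 2.5 give

$$\nu_\theta(\xi(z_i)=a_i\text{ for all }i)\longrightarrow\rho^k\,\theta_{a_1}\cdots\theta_{a_k}\qquad\text{as }\Delta(z)\to\infty.$$

The measure $\int\nu_\theta\,\pi(d\theta)$ therefore determines the moments of $\pi$, and hence $\pi$. □

**4. Proofs of Theorems 3 and 4.** In this section, $\xi_0$ is deterministic and dense, and times are integers. The first step is to show that the defect is exponentially small.

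LEMMA 4.1. *For all $z$ and $t\ge0$,*

$$1-\sum_aH_t^a(z)\le Ce^{-\gamma t}\qquad\text{and}\qquad\sum_aD_t^a(z)\le Ce^{-\gamma t}.$$

PROOF. For the first bound, it suffices to show that $(x,t)$ lives forever while $\xi_t(x)=0$ with probability at most $Ce^{-\gamma t}$. Let $t\geq1$, and let $M$ be the number of sites reached at time 1 by the dual paths from $(x,t)$.

Given these sites, the probability that each of them receives a death mark and no arrow during $(0,1)$ is $c^M$, for a constant $c>0$. On this event, $(x,t)$ does not live forever. Thus (2.1) gives

$$P(0<M\le\varepsilon t)\le Cc^{-\varepsilon t}e^{-\gamma t},$$

which is exponentially small when $\varepsilon$ is small.

If $M>\varepsilon t$, we can select at least $\varepsilon t/C$ of the sites at mutual distances larger than $2K$. Each of them has a probability bounded away from zero of being joined to an initial particle by a dual path within distance $K$. These events are independent, and each of them implies $\xi_t(x)\ne0$. This proves the first bound.

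The second follows from the first and Proposition 2.2, since

$$\sum_aD_t^a(z)\le E_z\Big[1-\sum_aH^a_{t-\tau}(Z)\Big]\le P_z(\tau>t/2)+Ce^{-\gamma t/2}.\qquad\square$$

*A single ancestral line.* Take $k=1$, so that the renewal chain is a random walk. Let $\kappa=E_0\tau$ and

$$U(t,y)=\sum_{m\ge0}P_0(\tau_m=t,\ Z_m=y).$$

Let $\varphi_t$ be the centered Gaussian density with covariance $(t/\kappa)\operatorname{Cov}(Z)$, which is a multiple of the identity.

LEMMA 4.2. *We have $\sum_y|U(t,y)-\varphi_t(y)/\kappa|\to0$ as $t\to\infty$.*

PROOF. Every step $(1,y)$ is possible. A step with $\tau=2$ is also possible. Indeed, the origin may have no death mark in $(-1,0]$, receive an arrow from a neighbor during that time, and have a death mark and no incoming arrow in $(-2,-1]$, while the neighbor has no death mark in $(-2,0]$ and lives forever. The step distribution is therefore strongly aperiodic in $\mathbb Z^{1+d}$. By symmetry, $\tau$ and $Z$ are uncorrelated.

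Write $w$ for the variance of $\tau$. The local limit theorem ([2], Section 22) gives, uniformly in $t$ and $y$,

$$P_0(\tau_m=t,\ Z_m=y)=\frac{e^{-(t-m\kappa)^2/(2mw)}}{\sqrt{2\pi mw}}\,\varphi_{m\kappa}(y)+o\big(m^{-(d+1)/2}\big).$$

Fix $\varepsilon>0$ and sum over the $m$ with $|t-m\kappa|\le A\sqrt t$. If $A$ is large, then for all large $t$,

$$U(t,y)\ge(1-\varepsilon)\varphi_t(y)/\kappa\qquad\text{whenever }|y|\le A\sqrt t.$$

Since $\varepsilon$ can be taken small and $A$ large, $\sum_y(\varphi_t(y)/\kappa-U(t,y))^+\to0$. On the other hand, $\sum_yU(t,y)\to1/\kappa$ by the renewal theorem, and $\sum_y\varphi_t(y)\to1$. The lemma follows. □

LEMMA 4.3. *The limits $v(x)$ exist and are bounded, and $v\equiv1$ if every site is initially occupied. Moreover, for each type $a$,*

$$H_t^a(0)-\sum_{x:\,\xi_0(x)=a}\varphi_t(x)\,v(x)\longrightarrow0.$$

PROOF. Give the particle initially at $x$ its own type, also called $x$. Lemmas 3.1 and 4.1 hold unchanged with countably many types. Iterating the definition of the defect, we get

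$$H^x_t(z)=\sum_{s=0}^t\sum_yU(t-s,y)\,D^x_s(z+y).\tag{4.1}$$

Lemma 4.1 gives $D_s^x(y)\le Ce^{-\gamma s}$, while (2.2) gives $D_s^x(y)\le H_s^x(y)\le Ce^{Cs-\gamma\|y-x\|}$. A weighted geometric mean of these bounds, with a small weight on the second, yields

$$0\le D^x_s(y)\le Ce^{-\gamma(s+\|y-x\|)}.\tag{4.2}$$

The function

$$v(x)=\frac1\kappa\sum_{s\ge0}\sum_yD_s^x(y)$$

is therefore bounded. Summing (4.1) over $z$ and using the renewal theorem shows that $\sum_zH_t^x(z)\to v(x)$. By (3.1) and (2.2),

$$EN_t(x)-\rho\sum_zH_t^x(z)\longrightarrow0,$$

so $v$ is the limit in Theorem 3. If every site is initially occupied, translation invariance gives $EN_t(x)=P(\xi_t(0)\ne0)\to\rho$, and so $v\equiv1$.

Finally, sum (4.1) at $z=0$ over the founders of type $a$, and write $y=x+u$. By (4.2), the difference in the statement is at most

$$C\sum_{s\ge0}\sum_ue^{-\gamma(s+\|u\|)}\sum_x\big|U(t-s,x+u)-\varphi_t(x)/\kappa\big|$$

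in absolute value, where $U=0$ at negative times. The inner sum is bounded and, by Lemma 4.2, tends to zero for fixed $s$ and $u$. Dominated convergence completes the proof. □

*Two ancestral lines.* The next step is to show that the limiting proportions are not random.

LEMMA 4.4. *Assume that $d\ge3$ and $k=2$, and let $\bar H^a_t(z)=H_t^{a_1}(z_1)H_t^{a_2}(z_2)$. Then*

$$\limsup_{t\to\infty}|H_t^a(z)-\bar H^a_t(z)|\le Cg(z).$$

PROOF. Fix $L$, and let $M$ be the first index $m$ with $\tau_m\ge t-L$. The numbers $t-\tau_m$ with $m<M$ are distinct integers larger than $L$. Adding the corresponding defects and using Lemma 4.1, we obtain

$$\big|H_t^a(z)-E_zH^a_{t-\tau_M}(Z_M)\big|\le Ce^{-\gamma L}.$$

The function $\bar H^a$ is the analog of $H^a$ for two independent copies of the process starting from $\xi_0$. The same argument therefore gives this bound for $\bar H^a$ and the independent chain, stopped at the corresponding index $\bar M$. By the coupling in Lemma 2.5,

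$$|H_t^a(z)-\bar H^a_t(z)|\le Ce^{-\gamma L}+Cg(z)+\bar E_z\max_{0\le s\le L}\big|H_s^a(\bar Z_{\bar M})-\bar H_s^a(\bar Z_{\bar M})\big|.$$

For $s\le L$, consider the event that $(y,s)$ lives forever and has a given type. By (2.1) and (2.2), it can be approximated, uniformly in $y$, by an event that depends only on the marks within a fixed distance of $y$. Two such events at distant sites are thus nearly independent, so the maximum tends to zero as $\Delta(\bar Z_{\bar M})\to\infty$.

As $t\to\infty$, we have $\bar M\to\infty$, and hence $\Delta(\bar Z_{\bar M})\to\infty$ by transience. Letting $t\to\infty$ and then $L\to\infty$ proves the lemma. □

*Proof of Theorem 3.* The assertions about $v$ are in Lemma 4.3. We claim that the law of $\xi_t$ converges if and only if $H_t^a(0)$ has a limit $\theta_a$ for each type $a$, and that the limit is then $\nu_\theta$.

Necessity follows from (3.1). For sufficiency, consider a limit point along integer times and use the notation of Section 3. Here $p=1$, and $q(a)=\theta_a$ for each type $a$ by Lemma 3.2. When $d\le2$, these numbers determine the limit point, which is $\nu_\theta$. When $d\ge3$, Lemmas 3.2 and 4.4, with $\Delta(z)\to\infty$, give $q(a,a)=\theta_a^2$. By Lemma 3.3, $\pi$ is then the point mass at $\theta$, and the limit point is again $\nu_\theta$. Noninteger times are treated as in the proof of Theorem 1. This proves the claim.

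By Lemma 4.3, $H_t^a(0)\to\theta_a$ if and only if $\int\varphi_tf_a\to\theta_a$, where $f_a$ equals $v(x)$ on the unit cube centered at each founder $x$ of type $a$, and vanishes elsewhere. The restriction to integer times does not matter, since $\|\varphi_t-\varphi_{\lfloor t\rfloor}\|_1\to0$.

To conclude, we use a theorem of Repnikov and Eidelman [15], which also follows from Wiener's Tauberian theorem. It states that, for a bounded measurable function $f$ on $\mathbb R^d$, the Gaussian means $\int\varphi_tf$ converge as $t\to\infty$ if and only if the averages of $f$ over the Euclidean balls centered at the origin converge as the radius tends to infinity, and that the two limits are then equal. Applying this to each $f_a$ completes the proof. □

*Proof of Theorem 4.* Let $N_t$ be the number of particles of the given type. By Lemma 4.3, $EN_t$ is bounded along the integers. Whenever $N_t\le M$, the type dies out during the next unit of time with conditional probability at least $c^M$, for a constant $c>0$. By the conditional Borel–Cantelli lemma, $N_t\to\infty$ almost surely on the event that the type survives. Fatou's lemma shows that this event has probability zero. □
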